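\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\lam}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{trace}

\begin{document}

\begin{center}
{\LARGE\bf Sharp heat kernel bounds for all 2-step nilpotent\\[0.15cm]
sub-Riemannian metrics, and gradient inequalities\\[0.25cm] in every step}
\vskip 0.5cm
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the heat kernel of every 2-step nilpotent sub-Riemannian metric, of any rank and corank, up to multiplicative constants independent of the time and of the point. The kernel is comparable to a Laplace integral over the initial covectors of geodesics, whose phase involves only the exponential map and the distance. One formula covers cut points, conjugate points and end points of abnormal minimizers. It follows that at every point $p_t\asymp t^{-\alpha}|\log t|^{\beta}e^{-d^2/2t}$ for small $t$, with $\alpha$ rational. By a separate argument, which does not depend on the step, we prove the inequality $|\nabla P_tf|\le CP_t|\nabla f|$ and the logarithmic Sobolev inequality for the heat kernel on all Carnot groups and all compact sub-Riemannian manifolds.
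\end{abstract}

\section{Introduction}

\subsection{Sub-Riemannian manifolds and their heat kernel}

Let $M$ be a connected manifold with a bracket generating distribution, a smooth scalar product on this distribution, and a smooth volume $\mu$. We write $d$ for the Carnot-Carath\'eodory distance, assumed complete, and $\nabla$ for the horizontal gradient. The operator $\frac12\operatorname{div}_\mu\nabla$ generates the heat semigroup $P_t$, whose kernel $p_t(q,q')$ is smooth, positive and symmetric.

By L\'eandre's theorem \cite{Leandre}, $-2t\log p_t\to d^2$ as $t\to0$. The remaining factor $p_t\,e^{d^2/2t}$ depends on the optimal synthesis: on how many minimizers join the two points, and on whether they are conjugate or abnormal. Our main aim is to find this factor for the nilpotent approximations of 2-step structures.

\subsection{2-step nilpotent metrics}

Fix linearly independent skew symmetric $m\times m$ matrices $L_1,\dots,L_k$, with $k\ge1$, and put $n=m+k$. The associated nilpotent metric, of rank $m$ and corank $k$, lives on the Carnot group $G=\R^m\times\R^k$ and is given in control form by
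\begin{equation}\label{eq:system}
\dot x=u,\qquad \dot y_h=\tfrac12\la L_hx,u\ra,\quad h=1,\dots,k,
\end{equation}
the speed being $|u|$. Every 2-step Carnot group is of this form. We take for $\mu$ the Lebesgue measure, and abbreviate $d(q)=d(0,q)$ and $p_t(q)=p_t(0,q)$.

For $r\in\R^k$ let $L_r=\sum r_hL_h$. The geodesic $\g_\lam$ issued from the origin with covector $\lam=(u_0,r)$ is the trajectory of \eqref{eq:system} with control
$$u_\lam(s)=e^{sL_r}u_0 .$$
The dilations $\delta_a(x,y)=(ax,a^2y)$ multiply distances by $a$, and
\begin{equation}\label{eq:scaling}
p_t(q)=t^{-m/2-k}\,p_1(\delta_{1/\sqrt t}\,q).
\end{equation}

\begin{remark}[Notation]
The letters $c,C$ denote positive constants that may change from line to line. They depend on the structure and on parameters declared fixed, but not on times, points or controls. We write $a\asymp b$ for $cb\le a\le Cb$.
\end{remark}

\subsection{Statement of the results}

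\subsubsection{History}

The joint study of geodesics and heat flow on these groups goes back to Gaveau \cite{Gaveau}. The optimal synthesis was obtained in corank 1 by Agrachev, Barilari and Boscain \cite{ABB}, and in corank 2 by Barilari, Boscain and Gauthier \cite{BBG}, who discovered that there the cut locus and the conjugate locus differ in general. Formulas for the distance in higher corank are due to Li and Zhang \cite{Li21,LZa,LZb}.

The heat kernel of $G$ is given by an explicit oscillatory integral, from which its size is hard to read. What is known about this size falls into three groups.
\begin{itemize}
\item[-] \emph{General bounds.} On any Carnot group $p_1$ is bounded below by a multiple of $e^{-(1+\eps)d^2/2}$ \cite{Varopoulos}, and above by $e^{-d^2/2}$ times a power of $1+d$ \cite{Sikora}. These bounds do not match.
\item[-] \emph{Small time asymptotics.} They were found off the cut locus by Ben Arous \cite{BenArous}. Barilari, Boscain and Neel \cite{BBN} treated the cut locus by a method of Molchanov \cite{Molchanov}, and uniform versions are in \cite{NS}. These results exclude abnormal minimizers.
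\item[-] \emph{Matching bounds on a whole group.} They have been proved one family at a time: for Heisenberg groups \cite{Li07,LZ19}, for H-type groups \cite{Eld1}, and for the free $(3,6)$ group \cite{LMZ}.
\end{itemize}
To our knowledge, matching bounds were not available even for the corank 2 metrics of \cite{BBG}.

A main use of such bounds has been the inequality $|\nabla P_tf|\le CP_t|\nabla f|$, which plays the role of a lower Ricci curvature bound and implies the logarithmic Sobolev inequality. It was proved by Li for the Heisenberg group \cite{Li06} (see also \cite{BBBC}), and later for other groups whose kernel had been estimated precisely, such as H-type groups \cite{Eld2} and the $(3,6)$ group \cite{MZ}. The weaker inequalities $|\nabla P_tf|^p\le C_pP_t|\nabla f|^p$ with $p>1$ hold on all Carnot groups \cite{DM,Melcher}, but the proof does not reach $p=1$. A version with $p=2$ and a larger time on the right hand side holds in great generality \cite{CJKS}.

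\subsubsection{The heat kernel in the nilpotent $(m,m+k)$ case}

For $q\in G$ and $\lam=(u_0,r)$ define
\begin{equation}\label{eq:h}
h_q(\lam)=\tfrac14|u_0|^2+d\big(\g_\lam(\tfrac12),q\big)^2 .
\end{equation}
This is the least value of $\frac12\int_0^1|u|^2$ among trajectories that follow $\g_\lam$ until time $\frac12$ and reach $q$ at time $1$. Its minimum is $d(q)^2/2$. It is the analogue, on the space of covectors, of the hinged energy function of \cite{BBN}, which is a function of the midpoint. Let
$$\Lambda_R=\{(u_0,r)\in\R^m\times\R^k:\ |r|\le R\}.$$

\begin{theorem}\label{t:main}
For every 2-step nilpotent metric there is $R_*$ such that, for each fixed $R\ge R_*$,
\begin{equation}\label{eq:main}
p_t(q)\ \asymp\ \frac1{t^n}\int_{\Lambda_R}e^{-h_q(\lam)/t}\,d\lam\qquad\text{for all } t>0,\ q\in G .
\end{equation}
Moreover, for all $t>0$ and $q\in G$,
\begin{equation}\label{eq:poly}
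c\Big(1+\frac{d(q)}{\sqrt t}\Big)^{-k}\le\ t^{m/2+k}\,e^{d(q)^2/2t}\,p_t(q)\ \le C\Big(1+\frac{d(q)}{\sqrt t}\Big)^{m-1}.
\end{equation}
\end{theorem}

The integral \eqref{eq:main} has no oscillation and no amplitude. An abnormal minimizer has an affine space of covectors, so it enters the integral in the same way as a continuous family of minimizers.

\begin{remark}
In corank 1 and 2 the phase is explicit. Indeed by \cite{Li21,LZa}
$$d(x,y)^2=\sup\big\{\la U_r\cot (U_r)\,x,x\ra+2\,r\cdot y:\ \|L_r\|<2\pi\big\},\qquad U_r=\tfrac i2L_r ,$$
and the condition $\|L_r\|<2\pi$ is the one given by the cut time of \cite{BBG}. Formula \eqref{eq:main} is particular to step 2: at $q=0$ its right hand side has order $t^{-(2n-m)/2}$, and in higher step the Hausdorff dimension exceeds $2n-m$.
\end{remark}

\subsubsection{Small time behavior}

Before the cut time the estimate takes a closed form. For a trajectory $\g$ with control $u$, let $\Gamma_\g$ be the $k\times k$ matrix with entries $\int_0^1\la L_hu,L_lu\ra\,ds$. The dimension of its kernel is the corank of the end-point map at $u$, so $\g$ is abnormal exactly when $\Gamma_\g$ is singular.

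\begin{theorem}\label{t:before}
Fix $\vartheta>1$. For all $t>0$ and all geodesics $\g$ from the origin that are optimal on $[0,\vartheta]$, the point $q=\g(1)$ satisfies
$$p_t(q)\asymp \frac{e^{-d(q)^2/2t}}{t^{n/2}\sqrt{\det(tI+\Gamma_\g)}}\ .$$
\end{theorem}

At an arbitrary point we obtain the following.

\begin{theorem}\label{t:exponents}
For every $q\in G$ there are a rational number $\alpha$ and an integer $\beta\ge0$ such that
$$p_t(q)\asymp t^{-\alpha}|\log t|^{\beta}e^{-d(q)^2/2t},\qquad 0<t\le\tfrac12,$$
with constants that here depend on $q$. Only finitely many pairs $(\alpha,\beta)$ occur in a given group. If $j$ is the dimension of the set of covectors of minimizers from $0$ to $q$, then
$$\tfrac12(n+j)\le\alpha\le n-\tfrac12 .$$
If $q$ is reached before the cut time by a geodesic of corank $\nu$, then $\alpha=(n+\nu)/2$ and $\beta=0$.
\end{theorem}

These are two-sided bounds. We do not prove that the ratio of the two sides has a limit.

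\subsubsection{Gradient inequalities}

It turns out that the gradient inequality does not require matching bounds, and holds in every step.

\begin{theorem}\label{t:gradient}
Let $M$ be one of the following:
\begin{itemize}
\item[(a)] a Carnot group of any step, or more generally a connected Lie group of polynomial growth, with a left-invariant sub-Riemannian metric and a Haar measure;
\item[(b)] a compact sub-Riemannian manifold without boundary, with a smooth volume.
\end{itemize}
There is $C$ such that, for all $t>0$, $q,q'\in M$ and $f\in C_c^\infty(M)$,
\begin{gather}
|\nabla_q\log p_t(q,q')|\le C\Big(\frac1{\sqrt t}+\frac{d(q,q')}t\Big),\label{eq:log}\\
|\nabla P_tf|\le C\,P_t|\nabla f|,\label{eq:BE}\\
P_t(f^2\log f^2)-P_t(f^2)\log P_t(f^2)\le C\,t\,P_t|\nabla f|^2 .\label{eq:LSI}
\end{gather}
\end{theorem}

For elliptic operators \eqref{eq:log} is a theorem of Sheu \cite{Sheu}. For sub-Riemannian manifolds, away from abnormal minimizers, see \cite{NS}.

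\subsection{Organization of the paper}

Section \ref{s:geo} contains the deterministic part. We show that any control can be moved close to a geodesic control, with a gain of energy proportional to the displacement. In Section \ref{s:heat} we compare both sides of \eqref{eq:main} with one sum over almost extremal controls, and prove Theorems \ref{t:main}, \ref{t:before} and \ref{t:exponents}. Section \ref{s:grad} proves Theorem \ref{t:gradient} and can be read on its own. The Appendix proves a local limit lemma used in Section \ref{s:heat}.

\section{Geodesics and almost extremal controls}\label{s:geo}

\subsection{The end-point map}

Let $\HH=L^2([0,1],\R^m)$, with norm $\|\cdot\|$, and put $E(u)=\frac12\|u\|^2$ and $\bar u=\int_0^1u$. The control $u$ steers the origin to $(\bar u,A(u))$, where for $\eta\in\R^k$
$$\eta\cdot A(u)=\tfrac12\la K_\eta u,u\ra,\qquad K_\eta u(s)=\tfrac12L_\eta\Big(\int_0^su-\int_s^1u\Big).$$
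The operator $K_\eta$ is symmetric and Hilbert-Schmidt, so $A$ is weakly continuous on bounded sets. We have $\frac{d}{ds}K_\eta u=L_\eta u$ and $\|K_\eta u\|\le\|L_\eta u\|$. In particular
\begin{equation}\label{eq:EL}
u_\lam-K_ru_\lam\ \text{ is a constant function},\qquad\lam=(u_0,r).
\end{equation}
The minimum of $E$ over the controls steering $0$ to $q$ is $d(q)^2/2$.

\begin{lemma}\label{l:ode}
Fix $R>0$ and an interval $I\subset[0,1]$ of positive length. Let $f$ be either $u_\lam-u_{\lam'}$ or $K_\eta u_\lam+b$, where $\lam,\lam'\in\Lambda_R$, $\eta\in\R^k$ and $b\in\R^m$. Then
$$\sup_{[0,1]}\big(|f|+|\dot f|\big)\le C\|f\|_{L^2(I)} .$$
\end{lemma}

\begin{proof}
Let $\chi_r$ be the characteristic polynomial of $L_r$. Every component of $f$ is annihilated by the monic operator $\frac d{ds}\chi_r(\frac d{ds})\chi_{r'}(\frac d{ds})$ of order $2m+1$. The pairs formed by $(r,r')$ and by a unit vector of Cauchy data make up a compact set. On it, both sides of the inequality are continuous, and the right hand side is positive because solutions are analytic.
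\end{proof}

\subsection{Correction of the vertical coordinate}

The next lemma is a form of the standard fact that $d^2$ is Lipschitz in the vertical directions. It defines the constant $R_0$.

\begin{lemma}\label{l:corr}
There is $R_0>0$ such that, for all $u\in\HH$ and $\zeta\in\R^k$, some $w\in\HH$ supported in $[\frac12,1]$ satisfies
$$\bar w=0,\qquad\la u,w\ra=0,\qquad A(u+w)=A(u)+\zeta,\qquad\|w\|^2\le R_0|\zeta| .$$
\end{lemma}

\begin{proof}
The vectors $\zeta_{ab}=(\la L_he_a,e_b\ra)_{h}$ span $\R^k$, since the $L_h$ are independent. As $\zeta_{ba}=-\zeta_{ab}$, we can write $\zeta=\sum_{i=1}^k\alpha_i\zeta_{a_ib_i}$ with $0\le\alpha_i\le C|\zeta|$. Split $\{1,\dots,k(k+2)\}$ into sets $J_1,\dots,J_k$ of $k+2$ elements. For $j\in J_i$ put
$$w_j(s)=\sqrt j\,\big(\cos(4\pi js)\,e_{a_i}+\sin(4\pi js)\,e_{b_i}\big)\,\mathbf 1_{[1/2,1]}(s).$$
Then $\bar w_j=0$ and $A(w_j)=\zeta_{a_ib_i}/16\pi$. For $j\ne j'$ we have $\la K_\eta w_j,w_{j'}\ra=0$ for all $\eta$.

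Orthogonality to $u$ and to all the $K_\eta u$ amounts to at most $k+1$ linear conditions. So for each $i$ they are satisfied by some combination $\sum_{j\in J_i}c_jw_j$ with $\sum_{j\in J_i}c_j^2=16\pi\alpha_i$. The sum $w$ of these $k$ combinations has the required properties.
\end{proof}

\subsection{Descent to an almost extremal control}

\begin{definition}
A control $v$ is an \emph{$\eps$-extremal for $q$} if it steers $0$ to $q$ and $\|v-u_\lam\|\le\eps$ for some $\lam\in\Lambda_{R_0}$.
\end{definition}

We produce such controls by a penalization in the spirit of Ekeland's principle \cite{Ekeland}.

\begin{lemma}\label{l:descent}
For every $\eps\in(0,1]$ there is $\delta>0$ with the following property. For every $q=(x,y)$ and every $u\in\HH$ with $\bar u=x$, there is an $\eps$-extremal $v$ for $q$ such that
\begin{equation}\label{eq:descent}
E(v)+\delta\|u-v\|\le E(u)+R_0|A(u)-y|+1 .
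\end{equation}
Moreover
\begin{equation}\label{eq:penalty}
\tfrac12d(q)^2=\min_{\bar u=x}\big(E(u)+R_0|A(u)-y|\big),
\end{equation}
and every control of least energy steering $0$ to $q$ equals $u_\lam$ for some $\lam\in\Lambda_{R_0}$.
\end{lemma}

\begin{proof}
On the affine space $\{\bar v=x\}$ the functional
$$J(v)=E(v)+R_0|A(v)-y|+\delta\|v-u\|$$
is coercive and weakly lower semicontinuous. Let $v_0$ be a minimizer. For every $w$ with $\bar w=0$,
$$\la v_0,w\ra+\max_{|r|\le R_0}\la -K_rv_0,w\ra+\delta\|w\|\ge0 .$$
Project the set $\{v_0-K_rv_0-e:\ |r|\le R_0,\ \|e\|\le\delta\}$ onto the functions of mean zero. The image is closed and convex, and the left hand side above is its support function. Hence the image contains $0$. Thus for some $|r|\le R_0$ and $\|e\|\le\delta$, the function $f=v_0-e$ differs from $K_rv_0$ by a constant. It solves $\dot f=L_rf+L_re$, so $\lam=(f(0),r)$ satisfies $\|v_0-u_\lam\|\le C\delta$.

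Apply Lemma \ref{l:corr} to $v_0$ and $\zeta=y-A(v_0)$, and put $v=v_0+w$. From $J(v_0)\le J(v)$ we get
$$\|w\|^2\le R_0|\zeta|\le\tfrac12\|w\|^2+\delta\|w\|,$$
so $\|w\|\le2\delta$. For small $\delta$ the control $v$ is therefore an $\eps$-extremal. Since $E(v)\le E(v_0)+R_0|\zeta|$, the left hand side of \eqref{eq:descent} is at most $J(v_0)+2\delta^2\le J(u)+1$.

Formula \eqref{eq:penalty} follows directly from Lemma \ref{l:corr}. It shows that a control of least energy minimizes $J$ with $\delta=0$, and then the first paragraph gives the last assertion.
\end{proof}

From now on $R\ge R_*:=R_0+1$ is fixed.

\begin{lemma}\label{l:hinge}
If $v$ steers $0$ to $q$, $\lam\in\Lambda_R$ and $\|v-u_\lam\|\le2$, then $h_q(\lam)\le E(v)+C$.
\end{lemma}

\begin{proof}
Put $w=u_\lam-v$ on $[0,\frac12]$. Let $\mathcal K$ be the space of the functions $K_\eta u_\lam+b$. It contains $u_\lam$ by \eqref{eq:EL}. By Lemma \ref{l:ode}, the linear form $f\mapsto-\int_0^{1/2}\la f,w\ra$ on $\mathcal K$ is bounded by $C\|f\|_{L^2(1/2,1)}$. Representing it by an element of $L^2(\frac12,1)$, we extend $w$ to $[0,1]$ with $\|w\|\le C$ and $w\perp\mathcal K$. Then $\bar w=0$ and
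$$E(v+w)-E(v)=\la v-u_\lam,w\ra+E(w),\qquad
\eta\cdot\big(A(v+w)-A(v)\big)=\la K_\eta(v-u_\lam),w\ra+\eta\cdot A(w).$$
So the energy and the vertical end point change by bounded amounts. Lemma \ref{l:corr} restores the end point at bounded cost, without modifying the control on $[0,\frac12]$, where it equals $u_\lam$.
\end{proof}

\subsection{Volumes in the space of covectors}\label{s:vol}

Divide $[0,1]$ into $N$ equal intervals. Let $\HH_N\subset\HH$ be the space of controls that are constant on each of them, and $\HH'$ its orthogonal complement. Let $\Pi$ and $\Pi'$ be the orthogonal projections onto $\HH_N$ and $\HH'$.

We have $\|\Pi'f\|\le\|\dot f\|/N$. So by Lemma \ref{l:ode}, for large $N$,
\begin{equation}\label{eq:low}
\|u_\lam-u_{\lam'}\|\le2\|\Pi(u_\lam-u_{\lam'})\|,\qquad\lam,\lam'\in\Lambda_R .
\end{equation}
Let $K'_\eta=\Pi'K_\eta|_{\HH'}$. If $w\in\HH'$ is supported in one of the intervals, so is $K_\eta w$. Therefore $K'_\eta$ is the direct sum of $N$ copies of $K^0_\eta/N$, where $K^0_\eta$ is the compression of $K_\eta$ to the functions of mean zero. Since $K_\eta^0\neq0$ for $\eta\ne0$,
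\begin{equation}\label{eq:blocks}
\|K'_\eta\|\asymp|\eta|/N,\qquad\|K'_\eta\|_{HS}\asymp|\eta|/\sqrt N,
\end{equation}
with constants independent of $N$. We fix $N\ge2$ so large that \eqref{eq:low} holds, that $\|K'_r\|\le\frac12$ for $|r|\le R_0$, and that Lemma \ref{l:llt} below applies. Except in the Appendix, constants may now depend on $N$.

To each control $u$ we attach a Euclidean norm on $\R^k$ and the volume of its unit ball:
$$|\eta|_u^2=|\eta|^2+\|\Pi'K_\eta u\|^2,\qquad D(u)=\vol\{\eta:\ |\eta|_u\le1\}.$$
Clearly $D\le C$, and for all $u,v\in\HH$
\begin{equation}\label{eq:slow}
|\eta|_v\le C(1+\|u-v\|)\,|\eta|_u,\qquad D(u)\le C(1+\|u-v\|)^kD(v).
\end{equation}

\begin{lemma}\label{l:vol}
For $\lam=(u_0,r)\in\Lambda_R$ we have
\begin{equation}\label{eq:norms}
|\eta|_{u_\lam}\asymp|\eta|+\|L_\eta u_\lam\|,\qquad\text{hence}\qquad D(u_\lam)\asymp\det(I+\Gamma_{\g_\lam})^{-1/2}.
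\end{equation}
For fixed $a\ge1$, the set $\{\lam'\in\Lambda_R:\|u_{\lam'}-u_\lam\|\le a\}$ has volume at most $CD(u_\lam)$. If $|r|\le R_0$, its volume is at least $cD(u_\lam)$.
\end{lemma}

\begin{proof}
On $[0,1/N]$ the function $\Pi'K_\eta u_\lam$ has the form $K_\eta u_\lam+b$. Lemma \ref{l:ode} gives $\|L_\eta u_\lam\|\le C\|\Pi'K_\eta u_\lam\|$, and \eqref{eq:norms} follows.

The function $f=u_{\lam'}-u_\lam$ solves $\dot f-L_{r'}f=L_{r'-r}u_\lam$ with $f(0)=u'_0-u_0$. Variation of constants in one direction, and Lemma \ref{l:ode} in the other, give
$$\|u_{\lam'}-u_\lam\|\asymp|u_0'-u_0|+\|L_{r'-r}u_\lam\| .$$
Since $|r'-r|\le2R$, our set is contained in $\{|u'_0-u_0|+|r'-r|_{u_\lam}\le C\}$. When $|r|\le R_0\le R-1$, it contains the same set with a small constant $c$ in place of $C$.
\end{proof}

\section{The nilpotent $(m,m+k)$ case}\label{s:heat}

\subsection{Conditioning on a polygonal path}

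We condition on finitely many modes, so that the remaining variational problem is convex. A finite dimensional reduction of this kind is used for the distance in \cite{LZb}.

The function $p_1$ is the density of $(B_1,Y)$, where $B$ is a Brownian motion in $\R^m$ and $\eta\cdot Y=\frac12\int_0^1\la L_\eta B,dB\ra$. Write the white noise as $\dot B=\xi+W$. Here $\xi$ is a standard Gaussian vector of $\HH_N$, and $W$ is an independent white noise on $\HH'$. As $\tr(\Pi K_\eta\Pi)=0$,
\begin{equation}\label{eq:Y}
\eta\cdot Y=\eta\cdot A(\xi)+\la\Pi'K_\eta\xi,W\ra+\eta\cdot\mathcal A(W).
\end{equation}
In this formula $\eta\cdot\mathcal A(W)=\frac12\sum_j\kappa_j(W_j^2-1)$, where $\kappa_j$ are the eigenvalues of $K'_\eta$ and $W_j$ are the coordinates of $W$ in an orthonormal eigenbasis.

For $\xi\in\HH_N$ and $|r|\le R_0$, the function $E-r\cdot A$ is uniformly convex on $\xi+\HH'$. Its minimizer is characterized by $\Pi'u=\Pi'K_ru$ and equals
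$$u(\xi,r)=\xi+(I-K'_r)^{-1}\Pi'K_r\xi .$$
Put
$$\psi(\xi,r,y)=\min_{u\in\xi+\HH'}\big(E(u)+r\cdot(y-A(u))\big).$$
This function is analytic, and its gradient in $r$ is $y-A(u(\xi,r))$. If $r$ maximizes $\psi(\xi,\cdot,y)$ on the ball $|r|\le R_0$, then either this gradient vanishes, or $|r|=R_0$ and the gradient is a positive multiple of $r$. In both cases
\begin{equation}\label{eq:saddle}
\psi(\xi,r,y)=E(u)+R_0|A(u)-y|,\qquad u=u(\xi,r).
\end{equation}

The following lemma is proved in the Appendix.

\begin{lemma}\label{l:llt}
If $N$ is large enough, the law of $Y$ given $\xi$ has a density $f_\xi(y)$, bounded and continuous in $(\xi,y)$. For $|r|\le R_0$ and $u=u(\xi,r)$,
$$e^{-E(\xi)}f_\xi(y)\le C\,D(u)\,e^{-\psi(\xi,r,y)} .$$
There is $c_0>0$ such that the reverse inequality, with $c$ in place of $C$, holds whenever
$$|\eta\cdot(y-A(u))|\le c_0|\eta|_u\qquad\text{for all }\eta\in\R^k.$$
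\end{lemma}

Let $\Xi_x=\{\xi\in\HH_N:\bar\xi=x\}$, with its Euclidean measure. For some constant $c_N>0$,
\begin{equation}\label{eq:rep}
p_1(x,y)=c_N\int_{\Xi_x}e^{-E(\xi)}f_\xi(y)\,d\xi .
\end{equation}
This holds at every point, because both sides are continuous densities of the same law.

\subsection{Proof of Theorem \ref{t:main}}

We have $h_{\delta_aq}(au_0,r)=a^2h_q(u_0,r)$. Together with \eqref{eq:scaling}, this reduces the theorem to $t=1$.

Fix a small $\eps\in(0,1]$, to be specified in step (ii), and let $\delta$ be given by Lemma \ref{l:descent}. Partition $\HH_N$ into a grid of unit cubes $Q$. For $q=(x,y)$ define
$$\omega(Q)=\sup\big\{D(v)e^{-E(v)}:\ v\text{ is an $\eps$-extremal for }q,\ \Pi v\in Q\big\},\qquad\Sigma(q)=\sum_Q\omega(Q),$$
with $\sup\emptyset=0$. The sum converges since $E(v)\ge E(\Pi v)$.

\medskip
\noindent{\bf Claim.} Both $p_1(q)$ and $\int_{\Lambda_R}e^{-h_q}\,d\lam$ are comparable to $\Sigma(q)$.

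\begin{proof}[Proof of the Claim]
Fix a small $\delta'\in(0,\delta]$, to be specified in step (iii), and put
$$\omega^*(Q)=\sum_{Q'}\omega(Q')e^{-\delta'\dist(Q,Q')/2}.$$
Then $\sum_Q\omega^*(Q)\le C\Sigma(q)$. If $v$ is an $\eps$-extremal for $q$ and $u$ is any control with $\Pi u\in Q$, then \eqref{eq:slow} gives
\begin{equation}\label{eq:star}
D(u)\,e^{-E(v)-\delta'\|u-v\|}\le C\omega^*(Q).
\end{equation}
We prove the four inequalities in turn.

\medskip
\noindent(i). \emph{Upper bound for $p_1$.} Let $\xi\in\Xi_x\cap Q$. Choose $r$ and $u$ as in \eqref{eq:saddle}, and let $v$ be given by Lemma \ref{l:descent}. By Lemma \ref{l:llt}, \eqref{eq:descent} and \eqref{eq:star},
$$e^{-E(\xi)}f_\xi(y)\le CD(u)e^{-E(u)-R_0|A(u)-y|}\le CD(u)e^{-E(v)-\delta\|u-v\|}\le C\omega^*(Q).$$
The sets $\Xi_x\cap Q$ have bounded measure, so \eqref{eq:rep} gives $p_1(q)\le C\Sigma(q)$.

\medskip
\noindent(ii). \emph{Lower bound for $p_1$.} Let $v$ be an $\eps$-extremal for $q$, with covector $\lam=(u_0,r)\in\Lambda_{R_0}$. Take $\xi\in\Xi_x$ with $\|\xi-\Pi v\|\le\eps$, and put $u=u(\xi,r)$. By \eqref{eq:EL} we have $u_\lam=u(\Pi u_\lam,r)$. The linear maps $u(\cdot,r)$ are uniformly bounded, so
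$$w=u-v\qquad\text{and}\qquad e=\tfrac12(u+v)-u_\lam$$
have norm at most $C\eps$. Also $\bar w=0$. By \eqref{eq:norms} and \eqref{eq:slow},
$$|\eta\cdot(A(u)-y)|=|\la K_\eta(u_\lam+e),w\ra|\le C\eps|\eta|_u ,$$
with $C$ independent of $\eps$. We choose $\eps$ so that $C\eps\le c_0$. Using \eqref{eq:EL} and $\bar w=0$,
$$\psi(\xi,r,y)-E(v)=\la(I-K_r)(u_\lam+e),w\ra=\la(I-K_r)e,w\ra\le C .$$
Lemma \ref{l:llt} now shows that $e^{-E(\xi)}f_\xi(y)\ge cD(v)e^{-E(v)}$ on the ball of $\Xi_x$ with center $\Pi v$ and radius $\eps$.

For each cube with $\omega(Q)>0$, choose an $\eps$-extremal $v_Q$ with $\Pi v_Q\in Q$ and $D(v_Q)e^{-E(v_Q)}\ge\omega(Q)/2$. The corresponding balls have bounded overlap. Hence $p_1(q)\ge c\Sigma(q)$.

\medskip
\noindent(iii). \emph{Upper bound for the integral.} Let $\lam\in\Lambda_R$. Let $u$ be a control of energy $h_q(\lam)$ that steers $0$ to $q$ and equals $u_\lam$ on $[0,\frac12]$. Lemma \ref{l:descent} gives an $\eps$-extremal $v$, with covector $\lam'$, such that
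$$E(v)+\delta\|u-v\|\le h_q(\lam)+1.$$
By Lemma \ref{l:ode},
$$\|u_\lam-v\|\le1+C\|u_\lam-u_{\lam'}\|_{L^2(0,1/2)}\le C(1+\|u-v\|).$$
For a small enough $\delta'$ it follows that $E(v)+\delta'\|u_\lam-v\|\le h_q(\lam)+C$. Then \eqref{eq:star} gives
$$e^{-h_q(\lam)}\le C\,\frac{\omega^*(Q)}{D(u_\lam)}\qquad\text{on }\ \Lambda(Q)=\{\lam\in\Lambda_R:\Pi u_\lam\in Q\}.$$
By \eqref{eq:low}, the controls $u_\lam$ with $\lam\in\Lambda(Q)$ are at bounded distance from one another. So Lemma \ref{l:vol} gives $\vol\Lambda(Q)\le CD(u_\lam)$ for each $\lam\in\Lambda(Q)$. The integral of $e^{-h_q}$ over $\Lambda(Q)$ is thus at most $C\omega^*(Q)$, and we sum over $Q$.

\medskip
\noindent(iv). \emph{Lower bound for the integral.} Let $\lam_Q\in\Lambda_{R_0}$ be a covector for $v_Q$. On the set $\{\lam\in\Lambda_R:\|u_\lam-u_{\lam_Q}\|\le1\}$ we have $h_q\le E(v_Q)+C$, by Lemma \ref{l:hinge}. This set has volume at least $cD(v_Q)$, by Lemma \ref{l:vol} and \eqref{eq:slow}. It therefore contributes at least $c\,\omega(Q)$ to the integral. These sets have bounded overlap, since on each of them $\dist(\Pi u_\lam,Q)\le2$.
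\end{proof}

The Claim proves \eqref{eq:main}. We turn to \eqref{eq:poly}. A control $v$ of least energy is an $\eps$-extremal by Lemma \ref{l:descent}, and $D(v)\ge c(1+d(q))^{-k}$ by \eqref{eq:slow}. This gives the lower bound.

For the upper bound, the triangle inequality gives
\begin{equation}\label{eq:hlow}
h_q(\lam)\ \ge\ \tfrac14|u_0|^2+\big(d(q)-\tfrac12|u_0|\big)_+^2\ \ge\ \tfrac12d(q)^2+\tfrac18\big(|u_0|-d(q)\big)^2 .
\end{equation}
Insert this in \eqref{eq:main} and integrate in polar coordinates for $u_0$. \qed

\subsection{Proof of Theorem \ref{t:before}}

By \eqref{eq:scaling} we may again take $t=1$. Let $u^*$ be the control of $\g$. By Lemma \ref{l:descent} it has a covector in $\Lambda_{R_0}$. In view of \eqref{eq:norms} and the Claim, we have to show that
$$\Sigma(q)\asymp D(u^*)e^{-d(q)^2/2}.$$
The lower bound holds because $u^*$ is an $\eps$-extremal.

For the upper bound, let $v$ steer $0$ to $q$, and put $X=E(v)-d(q)^2/2$. Extend $v$ by $u^*$ on $[1,\vartheta]$. The extended control steers $0$ to $\g(\vartheta)$, and its energy exceeds the minimum by $X$.

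After a linear change of time, Lemmas \ref{l:ode} and \ref{l:descent} apply on $[0,\vartheta]$, with constants depending on $\vartheta$. By \eqref{eq:descent} there is a geodesic control $u_\lam$, with $|r|\le C$, such that
$$\|v-u_\lam\|_{L^2(0,\vartheta)}\le C(1+X).$$
In particular $u^*-u_\lam$ satisfies this bound on $[1,\vartheta]$, hence on $[0,\vartheta]$ by Lemma \ref{l:ode}. Thus $\|v-u^*\|\le C(1+X)$, that is,
$$E(v)\ge\tfrac12d(q)^2+c\|v-u^*\|-C .$$
With \eqref{eq:slow} we get $\omega(Q)\le CD(u^*)e^{-d(q)^2/2}e^{-c\dist(\Pi u^*,Q)}$, and we sum over $Q$. \qed

\subsection{Proof of Theorem \ref{t:exponents}}

Using dilations we may assume $d(q)\le1$. By \eqref{eq:penalty}, \eqref{eq:saddle} and the definition of $\psi$,
$$\tfrac12d(x,y)^2=\min_{\xi\in\Xi_x}\ \max_{|r|\le R_0}\psi(\xi,r,y).$$
Since $\psi(\xi,0,y)=E(\xi)$, for bounded $(x,y)$ we can restrict $\xi$ to a ball. We recover the known fact that $d$ is subanalytic. Hence $(q,\lam)\mapsto h_q(\lam)$ is continuous and subanalytic. By \eqref{eq:hlow}, the sets
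$$S(q,s)=\{\lam\in\Lambda_R:\ h_q(\lam)\le\tfrac12d(q)^2+s\},\qquad d(q)\le1,\quad0<s\le1,$$
form a bounded subanalytic family. Let $V(q,s)>0$ be their volume.

By the theorem of Comte, Lion and Rolin \cite{CLR}, the volume of the members of a globally subanalytic family is a polynomial in globally subanalytic functions of the parameters and in their logarithms. For fixed $q$, these functions have Puiseux expansions in $s$. Therefore
$$V(q,s)\sim C_q\,s^a|\log s|^\beta\qquad(s\to0),$$
with $C_q>0$, $a$ rational and $\beta$ a nonnegative integer. By \eqref{eq:hlow} we have $a\ge\frac12$.

For $t\le\frac12$, the integral of $e^{-(h_q-d(q)^2/2)/t}$ over $S(q,1)$ equals
$$e^{-1/t}V(q,1)+\frac1t\int_0^1e^{-s/t}V(q,s)\,ds\ \asymp\ t^a|\log t|^\beta ,$$
with constants depending on $q$. By \eqref{eq:hlow}, the rest of $\Lambda_R$ contributes $O(e^{-1/2t})$. Theorem \ref{t:main} now gives the first assertion, with $\alpha=n-a\le n-\frac12$.

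The function $V$ is definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{DMM}. So are $a$ and $\beta$ as functions of $q$, since they are the limits of $\log V/\log s$ and of $\log(s^{-a}V)/\log|\log s|$. A definable set of rational numbers is finite. Hence only finitely many pairs $(\alpha,\beta)$ occur.

The covectors of minimizers form the analytic set $\{\g_\lam(1)=q,\ |u_0|=d(q)\}$. Take a compact piece of a $j$-dimensional submanifold of it, and choose $R$ so that this piece is interior to $\Lambda_R$. After a dilation, Lemma \ref{l:hinge} shows that $S(q,s)$ contains its $c\sqrt s$-neighborhood for small $s$. So $a\le(n-j)/2$, that is, $\alpha\ge(n+j)/2$.

The last assertion follows from Theorem \ref{t:before}, because $\det(tI+\Gamma_\g)$ vanishes to order $\nu$ at $t=0$. \qed

\section{Gradient inequalities}\label{s:grad}

\subsection{Gaussian bounds}

In this section $M$ is as in Theorem \ref{t:gradient}. We use the following classical facts.
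\begin{itemize}
\item[-] The measure $\mu$ is doubling, and $P_t1=1$.
\item[-] For every ball $B$ of radius $a$, $\int_B|f-f_B|\,d\mu\le Ca\int_{2B}|\nabla f|\,d\mu$, where $f_B$ is the mean of $f$ on $B$.
\item[-] With $\rho=d(q,q')^2/t$ and $V=\mu(B(q,\sqrt t))$,
\begin{equation}\label{eq:gauss}
p_t(q,q')\ge cV^{-1}e^{-C\rho},\qquad p_t(q,q')+\sqrt t\,|\nabla_qp_t(q,q')|\le CV^{-1}e^{-c\rho}.
\end{equation}
\end{itemize}
For case (a) see \cite{SC,VSC}. For case (b) see \cite{NSW,Jerison,JS}; there \eqref{eq:gauss} extends to $t\ge1$ by the spectral gap.

We omit the points $q,q'$ when no confusion can arise. By \eqref{eq:gauss} and doubling, there are $\kappa\ge2$ and $b>0$ such that
\begin{gather}
p_{\kappa t}\ge c\,e^{b\rho}p_t,\qquad\sqrt t\,|\nabla_qp_t|\le Cp_{\kappa t},\label{eq:G1}\\
c\,e^{-C\rho}p_t\le p_{t'}\le Ce^{C\rho}p_t\qquad\text{for }t/2\le t'\le\kappa t.\label{eq:G2}
\end{gather}

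\subsection{Dependence on time}

The exponents in \eqref{eq:gauss} do not match. We cut the Brownian bridge into short steps and change the duration of only one of them, so that this loss occurs only once, and on a short step.

\begin{lemma}\label{l:time}
Let $\rho=d(q,q')^2/t$, let $l\ge1$ be an integer, and put $\tau=t/l$. With constants independent of $l$,
\begin{align}
p_{t+(\kappa-1)\tau}&\ge c\,e^{b\rho/l}\,p_t,\label{eq:forward}\\
p_{t-s}&\ge c\,e^{-C\rho/l}\,p_t\qquad\text{for }0\le s\le\tau/2 .\label{eq:backward}
\end{align}
\end{lemma}

\begin{proof}
Put $z_0=q$ and $z_l=q'$. Let $\EE$ be the expectation for the probability density
$$p_t(q,q')^{-1}\prod_{i=1}^lp_\tau(z_{i-1},z_i)$$
on $M^{l-1}$. By the semigroup property, for each $i$ and each $\tau'>0$,
\begin{equation}\label{eq:one}
\frac{p_{t-\tau+\tau'}(q,q')}{p_t(q,q')}=\EE\,\frac{p_{\tau'}(z_{i-1},z_i)}{p_\tau(z_{i-1},z_i)} .
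\end{equation}
Let $\rho_i=d(z_{i-1},z_i)^2/\tau$. The triangle and Cauchy-Schwarz inequalities give $\sum\rho_i\ge\rho$.

For $\tau'=\kappa\tau$, the quantity \eqref{eq:one} is at least $c\,\EE e^{b\rho_i}$, by \eqref{eq:G1}. Averaging over $i$ and using the convexity of the exponential, we get \eqref{eq:forward}.

Next apply \eqref{eq:G1} to all the steps at once, and then \eqref{eq:G2}:
$$\EE\,e^{b\sum\rho_i}\le C^l\,p_{\kappa t}/p_t\le C^{l+1}e^{C\rho}.$$
Jensen's inequality gives $\sum\EE\rho_i\le C(l+\rho)$. So $\EE\rho_i\le C(1+\rho/l)$ for some $i$. For this $i$ and $\tau'=\tau-s$, the quantity \eqref{eq:one} is at least
$$c\,\EE e^{-C\rho_i}\ge c\,e^{-C\EE\rho_i},$$
by \eqref{eq:G2} and Jensen's inequality. This proves \eqref{eq:backward}.
\end{proof}

Introduce the length $\ell=t/(\sqrt t+d(q,q'))$, for which $t/\ell^2\ge1+\rho$. Let $t'\ge t$, and apply \eqref{eq:backward} at time $t'$ with $l=\lceil t'/\ell^2\rceil$. Then $d(q,q')^2/t'\le l$ and $t'/l\ge\ell^2/2$. So $p_{t'}\le Cp_{t'-s}$ for $0\le s\le\ell^2/4$. Iterating,
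\begin{equation}\label{eq:harnack}
p_{t+s}\le Ce^{Cs/\ell^2}p_t\qquad\text{for all }s\ge0 .
\end{equation}

\subsection{Proof of Theorem \ref{t:gradient}}

\noindent(i). \emph{Proof of \eqref{eq:log}.} Put $\tau=\ell^2/2<t$. By the semigroup property, \eqref{eq:G1} and \eqref{eq:harnack},
$$|\nabla_qp_t(q,q')|\le\int|\nabla_qp_\tau(q,z)|\,p_{t-\tau}(z,q')\,d\mu(z)\le\frac C{\sqrt\tau}\,p_{t+(\kappa-1)\tau}(q,q')\le\frac C\ell\,p_t(q,q').$$
This is \eqref{eq:log}. By symmetry it also holds for the gradient in $q'$.

\medskip
\noindent(ii). \emph{A weighted inequality.} We now prove an inequality of the type called a U-bound in \cite{HZ}. Fix $q$ and $t$, and regard $p_t=p_t(q,\cdot)$ and $d=d(q,\cdot)$ as functions on $M$.

\medskip
\noindent{\bf Claim.} There is $K_0$ such that, if $a\ge K_0\sqrt t$ and $\phi\ge0$ is a Lipschitz function supported in the annulus $\{a/2\le d\le2a\}$, then
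\begin{equation}\label{eq:annulus}
\frac at\int\phi\,p_t\,d\mu\le C\int|\nabla\phi|\,p_t\,d\mu .
\end{equation}

\begin{proof}[Proof of the Claim]
Fix $K$ with $ce^{bK/4}\ge2$, where $c$ is the constant of \eqref{eq:forward}. Put
$$l=\Big\lfloor\frac{a^2}{Kt}\Big\rfloor,\qquad t_0=\frac t{1+(\kappa-1)/l}.$$
If $K_0$ is large, then $l\ge\kappa$. Hence $t_0\ge t/2$ and $t-t_0\le Ct^2/a^2$.

On the annulus $d^2/(t_0l)\ge K/4$, so \eqref{eq:forward} at time $t_0$ gives $p_t\ge2p_{t_0}$ there. Moreover the length $\ell$ associated with $t_0$ is comparable to $t/a$ on the annulus. By \eqref{eq:log} and \eqref{eq:harnack}, for $t_0\le s\le t$,
$$|\nabla p_s|\le C\,\frac at\,p_s\le C\,\frac at\,p_{t_0}\le C\,\frac at\,p_t .$$
The heat equation now gives
$$\frac12\int\phi\,p_t\,d\mu\le\int\phi\,(p_t-p_{t_0})\,d\mu=-\frac12\int_{t_0}^t\!\int\la\nabla\phi,\nabla p_s\ra\,d\mu\,ds\le C\,\frac{t^2}{a^2}\cdot\frac at\int|\nabla\phi|\,p_t\,d\mu,$$
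which is \eqref{eq:annulus}.
\end{proof}

Let $g$ be bounded and Lipschitz. Let $K_1\ge K_0$, and put $a_j=2^jK_1\sqrt t$ for $j\ge0$. Take piecewise linear functions $\chi_j\ge0$ of $d$, supported in $\{a_j/2\le d\le2a_j\}$, such that $|\nabla\chi_j|\le2/a_j$ and $\sum\chi_j\le1$, with equality outside the ball $B=B(q,a_0)$. Apply \eqref{eq:annulus} to $\chi_j|g|$ and sum over $j$:
$$\int_{M\setminus B}\frac dt\,|g|\,p_t\,d\mu\le C\int|\nabla g|\,p_t\,d\mu+\frac C{K_1\sqrt t}\int|g|\,p_t\,d\mu .$$
Here $C$ does not depend on $K_1$, and all the integrals are finite. Outside $B$ we have $d/t\ge K_1/\sqrt t$. So for a large fixed $K_1$, the part of the last integral over $M\setminus B$ is absorbed by the left hand side. We obtain
\begin{equation}\label{eq:U}
\int\Big(\frac1{\sqrt t}+\frac dt\Big)|g|\,p_t\,d\mu\le C\int|\nabla g|\,p_t\,d\mu+\frac C{\sqrt t}\int_B|g|\,p_t\,d\mu .
\end{equation}

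\medskip
\noindent(iii). \emph{Proof of \eqref{eq:BE}.} Take $g=f-f_B$. On $2B$ we have $p_t\asymp1/\mu(B)$, by \eqref{eq:gauss} and doubling. The Poincar\'e inequality therefore bounds the last term of \eqref{eq:U} by $C\int|\nabla f|\,p_t\,d\mu$. Since $P_t1=1$, inequalities \eqref{eq:log} and \eqref{eq:U} give
$$|\nabla P_tf(q)|=\Big|\int g\,\nabla_qp_t(q,\cdot)\,d\mu\Big|\le C\int\Big(\frac1{\sqrt t}+\frac dt\Big)|g|\,p_t\,d\mu\le C\,P_t|\nabla f|(q).$$

\medskip
\noindent(iv). \emph{Proof of \eqref{eq:LSI}.} This is the usual semigroup interpolation, as in \cite{BBBC}. Let $F=f^2+\eps$ with $\eps>0$. By \eqref{eq:BE} and the Cauchy-Schwarz inequality, $|\nabla P_sF|^2\le C\,P_sF\cdot P_s(|\nabla F|^2/F)$. Hence
$$P_t(F\log F)-P_tF\log P_tF=\frac12\int_0^tP_{t-s}\Big(\frac{|\nabla P_sF|^2}{P_sF}\Big)ds\le Ct\,P_t\Big(\frac{|\nabla F|^2}F\Big)\le4Ct\,P_t|\nabla f|^2 .$$
Letting $\eps\to0$ completes the proof. \qed

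\section{Appendix: proof of Lemma \ref{l:llt}}

\subsection{Change of measure}

Let $u=u(\xi,r)$ and $u'=\Pi'u$. Replacing $W$ by $W+u'$ in \eqref{eq:Y} turns $Y$ into $A(u)+Z$, where
$$\eta\cdot Z=\la\Pi'K_\eta u,W\ra+\eta\cdot\mathcal A(W).$$
The Cameron-Martin weight of this shift is $e^{-E(u')-\la u',W\ra}$. Since $u'=\Pi'K_ru$, we have
$$\la u',W\ra=r\cdot Z-r\cdot\mathcal A(W).$$
Let $\mathbb P$ be the law of $W$, and put $M_r=\int e^{r\cdot\mathcal A(W)}d\mathbb P$. Then $M_r\asymp1$, because $\|K'_r\|\le\frac12$ and $\|K'_r\|_{HS}\le C$.

We show below that $Z$ has a continuous density $\varphi$ under the probability $\mathbb P_r=M_r^{-1}e^{r\cdot\mathcal A(W)}\mathbb P$. As $E(u)=E(\xi)+E(u')$, it follows that
\begin{equation}\label{eq:tilt}
e^{-E(\xi)}f_\xi(y)=M_r\,e^{-\psi(\xi,r,y)}\,\varphi(y-A(u)).
\end{equation}

\subsection{A uniform local limit estimate}

Until $N$ is fixed at the end of the proof, constants do not depend on $N$.

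Under $\mathbb P_r$ the noise $W$ is centered Gaussian with covariance $T^{-1}$, where $T=I-K'_r$ has spectrum in $[\frac12,\frac32]$. Fix $\eta$. Let $\mu_j$ be the eigenvalues of $T^{-1/2}K'_\eta T^{-1/2}$, and $b_j$ the coordinates of $T^{-1/2}\Pi'K_\eta u$ in an orthonormal eigenbasis. With independent standard Gaussian variables $g_j$,
$$\eta\cdot Z=a+\sum_jb_jg_j+\frac12\sum_j\mu_j(g_j^2-1),\qquad a=\frac12\tr(T^{-1}K'_rK'_\eta).$$
Let $\sigma(\eta)^2=|b|^2+\frac12\sum\mu_j^2$ be its variance, and $\mu_*=\max|\mu_j|$. The operators consist of $N$ identical blocks, so this maximum is attained at least $N$ times. By \eqref{eq:blocks},
\begin{equation}\label{eq:sigma}
\sigma^2\asymp\|\Pi'K_\eta u\|^2+\frac{|\eta|^2}N,\qquad\mu_*\asymp\frac{|\eta|}N,\qquad|a|+\mu_*\le\frac{C|\eta|}N\le\frac{C\sigma}{\sqrt N}.
\end{equation}

The characteristic function of $Z$ is
$$\widehat\varphi(\eta)=e^{ia}\prod_j(1-i\mu_j)^{-1/2}\exp\Big(-\frac{i\mu_j}2-\frac{b_j^2}{2(1-i\mu_j)}\Big).$$
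Taylor's formula and \eqref{eq:sigma} give
\begin{equation}\label{eq:conv}
\big|\log\widehat\varphi(\eta)+\tfrac12\sigma^2\big|\le|a|+C\mu_*\sigma^2\le\frac{C(\sigma+\sigma^3)}{\sqrt N}.
\end{equation}
Using $e^{-s}\le(1+4s/N)^{-N/4}$ for $s\ge0$, and then \eqref{eq:sigma}, we also get
\begin{equation}\label{eq:dom}
|\widehat\varphi(\eta)|\le(1+\mu_*^2)^{-N/4}\exp\Big(-\frac{|b|^2}{2(1+\mu_*^2)}\Big)
\le\Big(1+\mu_*^2+\frac{2|b|^2}N\Big)^{-N/4}\le\Big(1+\frac{c\,\sigma^2}N\Big)^{-N/4}.
\end{equation}
The last function decreases with $N$, and is integrable on $\R^k$ for $N>2k$. So $\varphi$ exists and is continuous. For $r=0$, the same bound with $\sigma^2\ge c|\eta|^2/N$ shows that $f_\xi(y)$ is bounded and jointly continuous.

Let $S$ be the covariance matrix of $Z$, so that $\sigma(\eta)=|S^{1/2}\eta|$. By \eqref{eq:conv} and \eqref{eq:dom}, as $N\to\infty$ the characteristic function of $S^{-1/2}Z$ tends to the standard Gaussian one in $L^1(\R^k)$, uniformly in $\xi$ and in $|r|\le R_0$. The densities then converge uniformly. Hence, for every large $N$,
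$$\varphi(z)\le C(\det S)^{-1/2}\ \text{ for all }z,\qquad\varphi(z)\ge c\,(\det S)^{-1/2}\ \text{ if }|S^{-1/2}z|\le1 .$$
The last condition means that $|\eta\cdot z|\le\sigma(\eta)$ for all $\eta$.

Now fix such an $N$. By \eqref{eq:sigma} we have $\sigma(\eta)\asymp|\eta|_u$, and so $(\det S)^{-1/2}\asymp D(u)$. The lemma follows from \eqref{eq:tilt}. \qed

\end{document}
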